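\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Type II blow-up for higher order semilinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large powers, the semilinear heat equation has singularities that form faster than the self-similar rate. Herrero and Vel\'azquez found them using ODE theory and the maximum principle. We construct such type II singularities for $u_t+\Ds u=|u|^{p-1}u$, for every real $s>1$ and in the whole Joseph--Lundgren supercritical range. For the biharmonic equation, Galaktionov had proposed this scenario on formal grounds.

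Our main tool is the Mellin transform, which turns the linearization at the singular steady state into a multiplier and a shift. The zeros of the multiplier give finitely many obstructions to blow-up at a given rate. Positivity of the Riesz potential takes the place of the maximum principle.

We obtain an infinite sequence of rates, each realized by a positive solution of finite energy that concentrates a regular steady state. Every rate persists, without symmetry, on a set of initial data of finite codimension.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Fix $s>1$, $n>2s$ and $p>1$. We are interested in how solutions of
\begin{equation}\label{eq}
\begin{cases}
u_t+\Ds u=|u|^{p-1}u,& x\in\R^n,\ t>0,\\
u|_{t=0}=u_0\in L^\infty(\R^n)
\end{cases}
\end{equation}
become singular. The order need not be an integer, but the model case is the biharmonic one, $s=2$. If the maximal existence time $T$ is finite, the blow-up is of \emph{type I} when $(T-t)^{1/(p-1)}\|u(t)\|_\infty$ stays bounded, and of \emph{type II} otherwise.

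For $s=1$, Herrero and Vel\'azquez \cite{HV} discovered a sequence of type II rates for $p$ above the Joseph--Lundgren exponent (see also \cite{Miz}). They expand the solution in Laguerre eigenfunctions around the singular steady state, and they control the core of the singularity by comparison with regular steady states.

For $s>1$ the heat kernel changes sign and there is no comparison principle. Galaktionov \cite{Gal} listed the analogous mechanism among five possible types of blow-up for $s=2$, and supported it by formal matched asymptotics. To our knowledge, it has remained open whether \eqref{eq} has any type II solution with supercritical $p$, for any $s>1$.

We show that it does. To state the results we need the function
\begin{equation}\label{kappa}
\kappa(z)=2^{2s}\frac{\Gamma(\frac{z+2s}2)\,\Gamma(\frac{n-z}2)}{\Gamma(\frac z2)\,\Gamma(\frac{n-2s-z}2)},
\qquad\text{for which}\quad \Ds|x|^{-z}=\kappa(z)|x|^{-z-2s}.
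\end{equation}
Set $m=\frac{2s}{p-1}$ and $\bar\gamma=\frac{n-2s}2$. We assume throughout that $p$ is Joseph--Lundgren supercritical, that is,
\begin{equation}\label{JL}
m<\bar\gamma\qquad\text{and}\qquad p\,\kappa(m)<\kappa(\bar\gamma).
\end{equation}
The first inequality says $p>\frac{n+2s}{n-2s}$. For each $s$, both hold if $n$ and then $p$ are large enough. Since $\kappa$ increases on $(0,\bar\gamma)$, there is a unique $\gamma\in(m,\bar\gamma)$ with $\kappa(\gamma)=p\kappa(m)$. The singular steady state and the operator linearized around it are
\[
U=\kappa(m)^{\frac1{p-1}}|x|^{-m},\qquad H=\Ds-q,\qquad q=pU^{p-1}=\kappa(\gamma)|x|^{-2s}.
\]
There is also a positive, bounded, radial steady state $Q$ with $Q=U-|x|^{-\gamma}+o(|x|^{-\gamma})$ at infinity (Proposition \ref{prop:Q}).

\begin{thm}\label{thm1}
Let $1<s<n/2$, assume \eqref{JL}, and let $k>\frac{\gamma-m}{2s}$ be an integer. There exist $b>0$ and a radial $u_0\in L^1\cap L^\infty$ such that the solution of \eqref{eq} blows up at $T=1$ and has the following properties.
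\begin{enumerate}
\item[(i)] With $\lambda_k(t)=\big(b(1-t)^k\big)^{1/(\gamma-m)}$,
\[
\lim_{t\to1}\big\|\lambda_k(t)^m\,u\big(t,\lambda_k(t)\,\cdot\,\big)-Q\big\|_\infty=0.
\]
In particular $\|u(t)\|_\infty\sim\|Q\|_\infty\big(b(1-t)^k\big)^{-\frac m{\gamma-m}}$, and the blow-up is of type II.
\item[(ii)] For $0<t<1$ we have $0<u\le2U$ and $u(t)\in L^1\cap H^s$.
\item[(iii)] The limit $u(1,x)$ exists for $x\ne0$, and $u(1,x)/U(x)\to1$ as $x\to0$.
\end{enumerate}
\end{thm}

The blow-up is of type II because $\frac{km}{\gamma-m}>\frac m{2s}=\frac1{p-1}$. Any other blow-up time is obtained by scaling. The solutions are positive, although the equation does not preserve positivity.

The second theorem removes the symmetry. Let $Z$ be the space of all $g$ with $\jp x^{n+s}g\in L^\infty$.

\begin{thm}\label{thm2}
Let $u_0$ and $b$ be those constructed in Theorem \ref{thm1}. There exist a finite dimensional space $\cC$ of bounded, compactly supported functions, a ball $\mathcal U\subset Z$ centered at $0$, and a Lipschitz map $e:\mathcal U\to\cC$ with $e(0)=0$, such that for every $g\in\mathcal U$ the solution with initial datum $u_0+g+e(g)$ blows up at $T=1$ and satisfies {\rm(i)--(iii)}.
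\end{thm}

Restricting $g$ to a closed complement of $\cC$ gives a Lipschitz graph of finite codimension on which the blow-up persists.

For $s=2$ we have $\kappa(z)=z(z+2)(n-2-z)(n-4-z)$. In this case \eqref{JL} means $n\ge13$ and $p>p_c(n)$, where $p_c(n)$ is the exponent of Gazzola and Grunau \cite{GG}.

\begin{cor}
If $n\ge13$ and $p>p_c(n)$, the equation $u_t+\Delta^2u=|u|^{p-1}u$ has positive type II solutions of finite energy, with infinitely many different rates.
\end{cor}

We do not treat equality in \eqref{JL}, nor the neutral case $2sk=\gamma-m$. We also make no attempt to find the optimal codimension.

Our starting point is the work of Chan, Fontelos and Gonz\'alez \cite{CFG}. They computed the spectrum of the fractional heat equation in self-similar variables by writing $\Ds$ as a Mellin multiplier composed with a shift, so that ODE arguments are replaced by complex analysis. They also noted that a Hardy potential has the right homogeneity for this method. Since $q$ is such a potential, their point of view applies to $H$, whatever its order.

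\medskip

We now place these results in the literature. For $s=1$, Matano and Merle \cite{MM} studied the absence of radial type II blow-up below the Joseph--Lundgren exponent, and Seki \cite{Seki} treated that exponent itself. Collot \cite{Col} constructed non-radial solutions for odd integer $p$. His proof follows \cite{MRR} and uses energy estimates in place of comparison, together with the second order structure of the linearized operator. Anisotropic singularities appear in \cite{CMR,dPMWZ}. For $s<1$, finite time type II blow-up at the Sobolev critical exponent is obtained in \cite{CWZ}, ordered families of steady states in \cite{HIK}, and sharp bounds for the (positive) heat kernel of $H$ in \cite{BGJP}.

For higher orders, self-similar blow-up was explored asymptotically and numerically in \cite{BGW}. Type I solutions for odd integer $s$ were constructed in \cite{GNZ}. The radial steady states for $s=2$ are studied in \cite{GG,Kar}.

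Several of our techniques have earlier sources. Shifting a Mellin contour to describe a conical singularity goes back to Kondrat'ev \cite{Kon}, and was carried out for fractional Hardy operators in \cite{ACDFGW}. Separating an inner from an outer problem is the principle of parabolic gluing \cite{CdPM}. Our construction of $Q$ is Diekmann's construction of travelling fronts \cite{Die}.

\medskip

Section \ref{sec:mot} explains the rates and the plan of the proof. Section \ref{sec:mellin} collects what we need about the Mellin symbol. In Section \ref{sec:fa} we prove weighted semigroup bounds that do not rely on a maximum principle. Section \ref{sec:lin} solves the linear problem, and Section \ref{sec:nl} proves both theorems. The appendices contain the construction of $Q$ and some standard kernel bounds.

\medskip

We use the following conventions.
\begin{itemize}
\item $\jp x=(1+|x|^2)^{1/2}$, and $B_r$ is the ball of radius $r$ centered at $0$.
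\item $L^\infty_c$ is the space of bounded functions with compact support in $\R^n\setminus\{0\}$.
\item Constants $C$ depend only on $n,s,p,k$ and on choices fixed in terms of these. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$.
\item Time runs over $0\le t<1$, and $\tau=1-t$.
\end{itemize}

\section{Motivation}\label{sec:mot}

This section is heuristic, and no proof depends on it.

\subsection{The case $s=1$}
To first order, $w=U-u$ solves $w_t+Hw=0$. For $s=1$ this equation has the solutions
\[
\psi_k=c\,\tau^k|x|^{-\gamma}L_k^{(\bar\gamma-\gamma)}\Big(\frac{|x|^2}{4\tau}\Big),
\]
where $L_k^{(\alpha)}$ is a Laguerre polynomial and $c$ is chosen so that $\psi_k\sim\tau^k|x|^{-\gamma}$ as $x\to0$. On the other hand, the rescaled steady state $\lambda^{-m}Q(x/\lambda)$ is close to $U-\lambda^{\gamma-m}|x|^{-\gamma}$ for $|x|\gg\lambda$. It matches $U-b\psi_k$ when $\lambda^{\gamma-m}=b\tau^k$. For general $s$, this $\lambda$ is much smaller than the parabolic scale $\tau^{1/2s}$ exactly when $2sk>\gamma-m$.

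\subsection{The higher order setting}
By \eqref{kappa}, $H|x|^{-z}=(\kappa(z)-\kappa(\gamma))|x|^{-z-2s}$. As in \cite{CFG}, the eigenvalue problem becomes a first order difference equation, which suggests
\[
\psi_k=\sum_{j=0}^kc_j\tau^{k-j}|x|^{-\gamma+2sj},\qquad
\big(\kappa(\gamma-2s(j+1))-\kappa(\gamma)\big)c_{j+1}=(k-j)c_j .
\]
These functions are hard to use directly. For non-integer $s$ they may grow too fast for $\Ds$ to be defined. Moreover, $\kappa-\kappa(\gamma)$ has further zeros, which may be complex or resonant.

We use the dual objects instead. The Fokker--Planck eigenfunctions of \cite{CFG} are time derivatives of the heat kernel, so pairing a datum with them gives the time derivatives of the solution at one point. Accordingly, we take the Taylor coefficients in $\tau$ of the solution at the blow-up time, and we read their singular parts at $x=0$ from the zeros of the symbol. Only finitely many of these parts are harmful, and the initial datum can be adjusted to cancel them.

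In the core we do not compare with steady states. We show that the linearized flow forgets its initial datum there, in a time much shorter than $\tau$.

\section{The Mellin symbol}\label{sec:mellin}

\subsection{Zeros of the symbol}
Let $I=(-\Delta)^{-s}$ be the Riesz potential. We also write $I(x)=c_{n,s}|x|^{2s-n}>0$ for its kernel. If $Y=Y(x/|x|)$ is a spherical harmonic of degree $N$ and $0<\re z<n-2s$, then
\begin{equation}\label{riesz}
I\big(|x|^{-z-2s}Y\big)=\frac{|x|^{-z}Y}{\kappa_N(z)},\qquad
\kappa_N(z)=2^{2s}\frac{\Gamma(\frac{N+z+2s}2)\,\Gamma(\frac{N+n-z}2)}{\Gamma(\frac{N+z}2)\,\Gamma(\frac{N+n-2s-z}2)}.
\end{equation}
This follows from the Fourier transform of homogeneous functions \cite[Chapter IV]{SW}. Here $\kappa_0=\kappa$, and $\kappa(z)=\Theta_s(z+2s)$ in the notation of \cite{CFG}.

Put $K\phi=I(q\phi)$, and let $\cM\phi(z)=\int_0^\infty r^z\phi(r\,\cdot)\frac{dr}r$ be the Mellin transform, which takes values in functions on the sphere. By \eqref{riesz}, $K$ acts on the component of degree $N$ as the Mellin multiplier $\kappa(\gamma)/\kappa_N(z)$. We also recall the Hardy--Rellich inequality \cite{Her}:
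\begin{equation}\label{hardy}
\kappa(\bar\gamma)\int|x|^{-2s}|f|^2\le\int|(-\Delta)^{s/2}f|^2 .
\end{equation}
Equivalently, $K$ has norm at most $\kappa(\gamma)/\kappa(\bar\gamma)<1$ on $L^2(q\,dx)$.

\begin{lemma}\label{lem:symbol}
We have $\kappa'>0$ on $(0,\bar\gamma)$. For $\re z$ in a compact subset of $(0,n-2s)$,
\[
|\kappa_N(z)|\asymp(1+N+|\im z|)^{2s},
\]
so only finitely many pairs $(N,z)$ there satisfy $\kappa_N(z)=\kappa(\gamma)$. The only such pair with $\gamma\le\re z\le\bar\gamma$ is $(0,\gamma)$, and this zero is simple.
\end{lemma}

\begin{proof}
Let $Y$ be zonal with pole $x_0$ and $Y(x_0)=1=\max|Y|$. Evaluating \eqref{riesz} at $x_0$ gives
\[
\frac1{\kappa_N(z)}=\int I(x_0-y)|y|^{-z-2s}Y(y/|y|)\,dy .
\]
Hence $|\kappa_N(z)|\ge\kappa(\re z)$, with equality only if $N=0$ and $z$ is real. The formula also shows that $1/\kappa$ is strictly convex on $(0,n-2s)$. It is symmetric about $\bar\gamma$, so $\kappa'>0$ on $(0,\bar\gamma)$. The two-sided bound is Stirling's formula.
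\end{proof}

\subsection{Choice of exponents}
Fix $k$ as in Theorem \ref{thm1}, and let $d=\gamma-m$ and $\theta=d/k<2s$. Choose $\delta>0$ with $3\delta\le d$, $\delta<\theta$ and $\gamma+\delta<\bar\gamma$. Set
\[
\gamma'=\gamma+\tfrac\delta2,\qquad \beta=\gamma+\delta,\qquad \nu=k+\tfrac\delta\theta\in(k,k+1),\qquad\text{so that}\quad \beta=m+\nu\theta .
\]
Next choose $\epsilon>0$ so small that
\begin{equation}\label{eps}
3\epsilon<m,\qquad\theta+3\epsilon\le2s,\qquad\frac{\delta+2\epsilon}{2s}<\frac\delta\theta,
\end{equation}
and so that no $\kappa_N-\kappa(\gamma)$ vanishes in $\gamma-2\epsilon\le\re z<\gamma$. Finally, let
\[
\beta_j=m+j\theta-2\epsilon\quad(0\le j<k),\qquad\beta_k=\gamma-\epsilon .
\]
Then $\beta_{j+1}\le\beta_j+2s-\epsilon$ for $j<k$.

The following is proved in Appendix \ref{app:Q}.

\begin{prop}\label{prop:Q}
There is a continuous radial function $Q\asymp\jp x^{-m}$ with $Q=I(Q^p)$ such that $W=U-Q$ satisfies
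\[
0\le W\le|x|^{-\gamma},\qquad\big|W-|x|^{-\gamma}\big|\le C|x|^{-\beta}.
\]
\end{prop}

We write $Q_\lambda=\lambda^{-m}Q(\cdot/\lambda)$ and $W_\lambda=U-Q_\lambda$. Note that
\begin{equation}\label{Vbound}
0\le q-pQ_\lambda^{p-1}\le Cq\min\{1,(\lambda/|x|)^d\}.
\end{equation}

\section{Functional analysis}\label{sec:fa}

\subsection{Weighted spaces}
A \emph{tail} is a radial function $\omega$, equal to $1$ on $B_1$, such that $\omega(r)$ is non-increasing and $r^{n+s}\omega(r)$ is non-decreasing. The smallest tail is $\omega^*=\min\{1,|x|^{-n-s}\}$. Splitting the integral at $|y|=|x|/2$ shows that every tail satisfies
\begin{equation}\label{tail}
\jp\cdot^{-n-2s}*\omega\le C\omega .
\end{equation}
For $\sigma\ge0$ put $\omega_\sigma=\omega\max\{1,|x|^{-\sigma}\}$, and let $X_\sigma$ be the space with norm $\|f\|_\sigma=\|f/\omega_\sigma\|_\infty$. We write $X^\circ_\sigma$ when $\omega=1$, and $\dot X_\sigma$ when $\omega_\sigma=|x|^{-\sigma}$.

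The class of tails is stable under zooming in. Precisely, if $\ell\le1$ and $\sigma\le n+s$, there is a tail $\tilde\omega$ with
\begin{equation}\label{zoom}
\omega_\sigma(\ell x)=\ell^{-\sigma}\tilde\omega_\sigma(x).
\end{equation}

Let $a$ be any measurable function with $0\le a\le q$. This class of potentials is invariant under scaling. By \eqref{hardy}, $L_a=\Ds-a$ is a non-negative self-adjoint operator with form domain $H^s$. We set $S_a(t)=e^{-tL_a}$ and $S(t)=e^{-tH}$. All constants in this section are independent of $a$ and of the tail.

\subsection{Resolvent and semigroup}

\begin{lemma}\label{lem:res}
Let $\gamma<\sigma<\bar\gamma$, $|\mu|\ge1$ and $|\arg\mu|\le3\pi/4$. For $f\in H^{-s}\cap X_{\sigma+2s}$,
\[
\|(L_a+\mu)^{-1}f\|_\sigma\le C_\sigma\|f\|_{\sigma+2s}.
\]
\end{lemma}

\begin{proof}
By \eqref{zoom} with $\ell=|\mu|^{-1/2s}$, we may assume $|\mu|=1$. Fix $c_0>1$ with $c_0\kappa(\gamma)<\kappa(\sigma)$. By Appendix \ref{app:ker}, for all small $r$ the kernel $G_\mu$ of $(\Ds+\mu)^{-1}$ satisfies
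\[
|G_\mu|\le c_0I\one_{B_r}+C_r\jp\cdot^{-n-2s}.
\]
The function $\phi=(L_a+\mu)^{-1}f$ lies in $H^s\subset L^2(q\,dx)$ and equals $G_\mu*(a\phi+f)$. Hence, for $\Lambda\ge1$,
\begin{equation}\label{pointwise}
|\phi|\le\mathcal A|\phi|+|G_\mu|*|f|+C_{r,\Lambda}\|q\phi\|_{L^1(B_\Lambda)}\jp\cdot^{-n-2s},
\end{equation}
where $\mathcal A$ is the positive operator
\[
\mathcal Ag=c_0(I\one_{B_r})*(qg)+C_r\jp\cdot^{-n-2s}*(\one_{B_\Lambda^c}qg).
\]

Take $g=\omega_\sigma$. By \eqref{riesz}, the first term is at most $c_0\frac{\kappa(\gamma)}{\kappa(\sigma)}\omega_\sigma$ in $B_{1/2}$. Elsewhere it is at most $Cr^{2s}\omega_\sigma$. By \eqref{tail}, the second term is at most $CC_r\Lambda^{-2s}\omega$. On $L^2(q\,dx)$ the two terms have norms at most $c_0\kappa(\gamma)/\kappa(\bar\gamma)$ and $CC_r\Lambda^{-s}$. So we can fix $r$ small and then $\Lambda$ large in such a way that $\mathcal A$ is a strict contraction on both $X_\sigma$ and $L^2(q\,dx)$.

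Now iterate \eqref{pointwise}. Since $\mathcal A^j|\phi|\to0$ in $L^2(q\,dx)$ and $|G_\mu|*\omega_{\sigma+2s}\le C\omega_\sigma$, we get
\begin{equation}\label{almost}
\|\phi\|_\sigma\le C\|f\|_{\sigma+2s}+C\|q\phi\|_{L^1(B_\Lambda)}.
\end{equation}

We bound the last term by duality. Let $|g|\le q\one_{B_\Lambda}$ and $\psi=(L_a+\mu)^{-1}g$. By \eqref{hardy}, $\|g\|_{H^{-s}}\le C$. Thus $\|\psi\|_{H^s}\le C$ and $\|q\psi\|_{L^1(B_\Lambda)}\le C$. Applying \eqref{almost} to $g$, with the tail $\omega^*$, gives $|\psi|\le C\omega^*_\sigma$. Since $2\sigma+2s<n$,
\[
\Big|\int g\phi\Big|=\Big|\int f\psi\Big|\le C\|f\|_{\sigma+2s}\int\omega_{\sigma+2s}\,\omega^*_\sigma\le C\|f\|_{\sigma+2s}.
\]
Taking the supremum over $g$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:semi}
Let $\gamma'\le\sigma\le\beta+2s$ and $j\ge0$. For $0<t\le1$,
\begin{equation}\label{semi}
|L_a^jS_a(t)f|\le C_j\,t^{-j}\min\{1,|x|t^{-1/2s}\}^{\sigma-\gamma'}\,\omega_\sigma\,\|f\|_\sigma .
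\end{equation}
In $\dot X_\sigma$ the same holds for all $t>0$.
\end{prop}

\begin{proof}
First let $f\in L^2\cap X_\sigma$. We have
\[
L_a^je^{-L_a/2}=\frac1{2\pi i}\int(-\mu)^je^{\mu/2}(L_a+\mu)^{-1}d\mu,
\]
where the contour is the boundary of the region in Lemma \ref{lem:res}. By that lemma, this operator maps $X_{\beta+2s}$ to $X_\beta$, and $X_{\gamma'+2s}$ to $X_{\gamma'}$. As $\beta\le\gamma'+2s$, composition shows that $L_a^jS_a(1)$ maps $X_{\beta+2s}$ to $X_{\gamma'}$. This gives \eqref{semi} for $t=1$. The other times follow by scaling and \eqref{zoom}, with $\ell=t^{1/2s}$.

In particular, for $g\in L_c^\infty$ the function $L_a^jS_a(t)g$ is bounded by a multiple of $\omega^*_{\gamma'}$. This weight is integrable against every $f\in X_{\beta+2s}$, because $\gamma'+\beta+2s<n$. We can therefore define $L_a^jS_a(t)f$ by transposition. The bound \eqref{semi} passes from the truncations of $f$ to $f$ by dominated convergence.
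\end{proof}

We record three consequences. For $\gamma'\le\sigma'\le\sigma\le\beta+2s$ and $t\le1$,
\begin{equation}\label{S1}
\|L_a^jS_a(t)f\|_{\sigma'}\le C_jt^{-j-\frac{\sigma-\sigma'}{2s}}\|f\|_\sigma .
\end{equation}
Since $\beta>\gamma'$, integrating \eqref{semi} in time gives, for $t\le1$,
\begin{equation}\label{S2}
\Big\|\int_0^tS_a(t')f(t')\,dt'\Big\|_\beta\le C\sup_{t'}\|f(t')\|_{\beta+2s}.
\end{equation}
Both estimates hold for all $t>0$ in the spaces $\dot X$. Finally, \eqref{semi} with $\omega=1$ and $t=1$ gives, after scaling,
\begin{equation}\label{S3}
|S_a(t)f|\le C\max\{1,t^{1/2s}/|x|\}^{\gamma'}\|f\|_\infty\qquad(t>0).
\end{equation}

All equations below are understood in the sense of distributions. For $v$ bounded in $X^\circ_\beta$ and $f$ bounded in $X^\circ_{\beta+2s}$, the equation $v_t+L_av=f$ is equivalent to Duhamel's formula with $S_a$. For $a=0$ this is standard, since all terms lie in $L^1+L^\infty$. The general case follows by inserting the perturbation identities
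\[
S_a(t)-S_0(t)=\int_0^tS_a(t-t')aS_0(t')\,dt'=\int_0^tS_0(t-t')aS_a(t')\,dt' .
\]
These hold on $L^2$ in the form sense. By \eqref{semi}, all the integrals involved converge absolutely after testing against $L_c^\infty$.

\subsection{Two local estimates}
The first estimate says that the flow forgets its initial datum near the origin.

\begin{lemma}\label{lem:forget}
Let $\ell\ge1$ and $0\le h\le\ell^{2s}$. Suppose that $z_t+L_az=g$ on $[-h,0]$, with
\[
|g|\le A\big(|x|^{-\beta-2s}+\ell^{-\beta-2s}\big),\qquad|z(-h)|\le(A+M)|x|^{-\beta}+A\ell^{-\beta},
\]
where $M=0$ if $h<\ell^{2s}$. Then
\[
|z(0,x)|\le C\big(A+M(|x|/\ell)^{\delta/2}\big)|x|^{-\beta}\qquad\text{for }|x|\le\ell .
\]
\end{lemma}

\begin{proof}
Use Duhamel's formula, and split $g$ and $z(-h)$ according to the terms in their bounds. The power terms are estimated by \eqref{S2} and \eqref{semi} in the spaces $\dot X$. For the constant terms use \eqref{S3}, whose weight is at most $(\ell/|x|)^\beta$ when $t\le\ell^{2s}$ and $|x|\le\ell$.
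\end{proof}

\begin{lemma}\label{lem:smooth}
Let $0\le h\le1$. Suppose that on $[-h,0]$
\[
|z|\le A(1+|x|^{-\beta}),\qquad|z_t+\Ds z|\le C(|z|+A),
\]
and that $|z(-h)|\le A$ if $h<1$. Then $\|z(0)\|_\infty\le CA$.
\end{lemma}

\begin{proof}
Let $0<\sigma<n$. By Appendix \ref{app:ker}, $|f|\le|x|^{-\sigma}$ implies $|S_0(t)f|\le C\min\{t^{-\sigma/2s},|x|^{-\sigma}\}$. The integral of this bound over $0<t<1$ is at most $C(1+|x|^{-(\sigma-s)_+})$. So each use of Duhamel's formula lowers the exponent of the singularity by $s$. If $h=1$ we shorten the time interval slightly at each step, and if $h<1$ we always start from $-h$. Finitely many steps suffice.
\end{proof}

\section{The linear problem via Mellin transform}\label{sec:lin}

\subsection{Behavior at the origin}

\begin{lemma}\label{lem:exp}
Let $0<\sigma'<\sigma<\gamma$. There is a finite dimensional space $\cE\subset X^\circ_{\gamma'}$ of solutions of $H\zeta=0$, all tending to zero at infinity, such that
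\[
\phi\in X^\circ_{\gamma'},\quad H\phi\in X^\circ_{\sigma'+2s}\qquad\Longrightarrow\qquad\phi\in\cE+X^\circ_\sigma .
\]
If $\sigma'=\gamma-2\epsilon$, then $\cE$ is spanned by $|x|^{-\gamma}$.
\end{lemma}

\begin{proof}
We first localize. The function $\phi_1=\phi-I(\one_{B_1}(q\phi+H\phi))$ lies in $L^1+L^\infty$, and $\Ds\phi_1$ is bounded. The identity $\phi_1=S_0(1)\phi_1+\int_0^1S_0(t)\Ds\phi_1\,dt$ then shows that $\phi_1$ is bounded. So $\psi=\one_{B_1}\phi$ satisfies
\[
\psi-K\psi=h,\qquad|h|\le C\min\{|x|^{-\sigma'},|x|^{2s-n}\}.
\]
Take Mellin transforms on the line $\re z=\bar\gamma$. For the components of degree $N$ we get
\[
\cM\psi_N=\cM h_N+\frac{\kappa(\gamma)}{\kappa_N-\kappa(\gamma)}\cM h_N .
\]
Here $\cM h_N$ is holomorphic in $\sigma'<\re z<n-2s$ and bounded on closed substrips.

Choose $\sigma''\in(\sigma',\sigma]$ so that no $\kappa_N-\kappa(\gamma)$ vanishes on $\re z=\sigma''$. In the inversion formula, move the line of integration from $\re z=\bar\gamma$ to $\re z=\sigma''$. This is allowed because the multiplier is $O(|z|^{-2s})$ by Lemma \ref{lem:symbol}. We obtain $\psi=\zeta+\psi'$, where $\zeta$ is a finite sum of residues. The multipliers are bounded on the new line uniformly in $N$, so Plancherel's theorem gives $|x|^{\sigma''}\psi'\in L^2(|x|^{-n}dx)$.

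The possible residues span a finite dimensional space $\cE$. Its elements are combinations of functions $|x|^{-z}(\log|x|)^iY$ with $\sigma''<\re z\le\gamma$. Applying $1-K$ under the residue cancels the pole. Hence $K\zeta=\zeta$, that is, $H\zeta=0$.

It follows that $\psi'=K\psi'+h$, and so $\psi'=K^J\psi'+\sum_{i<J}K^ih$ for every $J$. On the cylinder $\R\times\mathbb S^{n-1}$, the kernel of $|x|^{\sigma''}K|x|^{-\sigma''}$ decays exponentially and has a singularity of order $2s-n$ on the diagonal. By Young's inequality this operator maps $L^r$ to $L^{r'}$ whenever $0\le\frac1r-\frac1{r'}<\frac{2s}n$. Taking $J$ large gives $|\psi'|\le C|x|^{-\sigma''}$, so $\phi-\zeta\in X_\sigma^\circ$.

The last assertion follows from Lemma \ref{lem:symbol} and the choice of $\epsilon$.
\end{proof}

\subsection{Taylor coefficients at the blow-up time}
For $0\le i\le k$, let $\cJ_i$ be the space of tuples $(v_i,\dots,v_k)$ of elements of $X^\circ_{\gamma'}$ such that
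\[
Hv_j-(j+1)v_{j+1}\in X^\circ_{\beta_j+2s-\epsilon}\qquad(i\le j\le k),
\]
where $v_{k+1}$ is read as $0$. It is a Banach space under the sum of all these norms. Let $\cG_i\subset\cJ_i$ be the subspace of \emph{good} tuples, meaning those with $v_j\in X^\circ_{\beta_j}$ for all $j$. For $e\in X^\circ_\beta$, the Taylor coefficients in $\tau$ of $S(1-\tau)e$ define
\[
J_ie=\Big(\frac1{j!}H^jS(1)e\Big)_{i\le j\le k}.
\]
By \eqref{S1}, $J_i:X^\circ_\beta\to\cJ_i$ is bounded.

\begin{prop}\label{prop:jets}
There is a finite dimensional space $\cC\subset L_c^\infty$ such that each $v\in\cJ_0$ determines a unique $e\in\cC$ with $v+J_0e\in\cG_0$. Moreover,
\[
\|e\|_\infty+\sum_j\|(v+J_0e)_j\|_{X^\circ_{\beta_j}}\le C\|v\|_{\cJ_0},
\]
and $e$ is radial when $v$ is.
\end{prop}

\begin{proof}
We show by downward induction on $i$ that $\cG_i$ has finite codimension in $\cJ_i$, and that $\cJ_i=\cG_i+J_i(L^\infty_c)$.

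Let $v\in\cJ_i$. By induction we may subtract $J_ie$, with $e$ in a fixed finite dimensional subspace of $L^\infty_c$, and assume that $v_j\in X^\circ_{\beta_j}$ for $j>i$. (For $i=k$ there is nothing to subtract.) Since $\beta_{i+1}\le\beta_i+2s-\epsilon$, we then have $Hv_i\in X^\circ_{\beta_i+2s-\epsilon}$. By Lemma \ref{lem:exp}, $v$ differs from a good tuple by $(\zeta,0,\dots,0)$ for some $\zeta\in\cE$. So $\cG_i$ has finite codimension.

With the norms $X^\circ_{\beta_j}$ added, $\cG_i$ is a Banach space continuously embedded in $\cJ_i$. By the open mapping theorem it is closed in $\cJ_i$, and its two norms are equivalent. Hence $\cG_i+J_i(L_c^\infty)$ is closed as well. It therefore suffices to approximate $(\zeta,0,\dots,0)$ by elements of $J_i(L^\infty_c)$.

Let $f=\one_{B_M}\zeta$. This function lies in $\dot X_{\gamma'}\cap\dot X_\beta$, and it tends to $\zeta$ in $X^\circ_{\gamma'}$ as $M\to\infty$. For $\mu>0$ set
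\[
R_\mu=\int_0^\infty e^{-\mu t}S(t)\,dt,\qquad e_\mu=R_\mu^if .
\]
By \eqref{S1}, the operators $\mu R_\mu$ are uniformly bounded on $\dot X_{\gamma'}$, and $\mu R_\mu f\to0$ in that space as $\mu\to0$. For $i\le j\le k+1$ it follows that
\[
H^jS(1)e_\mu=H^{j-i}S(1)(1-\mu R_\mu)^if\longrightarrow H^{j-i}S(1)\zeta\qquad\text{in }X^\circ_{\gamma'},
\]
if we let $\mu\to0$ and then $M\to\infty$. The limit is $\zeta$ for $j=i$, and $0$ for $j>i$. Thus $J_i(i!\,e_\mu)\to(\zeta,0,\dots,0)$ in $\cJ_i$. Finally, $e_\mu\in\dot X_{\gamma'}$ is the limit in $X^\circ_\beta$ of its truncations to annuli. This completes the induction.

The same argument works within radial functions. Choose first a radial space that $J_0$ maps bijectively onto a complement of the good radial tuples. Then enlarge it to a space $\cC$ that $J_0$ maps bijectively onto a complement of $\cG_0$. The estimate holds because $\cG_0$ is closed and its two norms are equivalent.
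\end{proof}

\subsection{The outer problem}
We now regard functions as depending on $\tau\in(0,1]$. Let $\cX$ and $\cY$ be the Banach spaces of functions
\[
\phi=\sum_{j=0}^k\tau^j\phi_j(x)+\phi_*(\tau,x),\qquad f=\sum_{j=0}^k\tau^jf_j(x)+f_*(\tau,x),
\]
with the norms
\[
\|\phi\|_\cX=\sum_j\|\phi_j\|_{\beta_j}+\sup_\tau\frac{\|\phi_*(\tau)\|_\beta}{\tau^\nu},\qquad
\|f\|_\cY=\sum_j\|f_j\|_{\beta_j+2s-\epsilon}+\sup_\tau\frac{\|f_*(\tau)\|_{\beta+2s}}{\tau^\nu}.
\]
Let $\cX'\supset\cX$ be defined like $\cX$, with $\beta_k$ replaced by $\gamma$. The \emph{inner region} is
\[
\Omega=\{(\tau,x):|x|<\rho\},\qquad\rho=\tau^{1/\theta}.
\]
Since $\tau^j|x|^{-m-j\theta}=|x|^{-m}(\rho/|x|)^{j\theta}$ and $\beta=m+\nu\theta$, we have
\begin{equation}\label{size}
|\phi|\le C\|\phi\|_\cX\,\tau^\nu\min\{|x|,\rho\}^{-\beta},\qquad
|f|\le C\|f\|_\cY\,\tau^\nu\min\{|x|,\rho\}^{-\beta-2s}.
\end{equation}

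\begin{prop}\label{prop:outer}
For $\phi^0\in X_\beta$ and $f\in\cY$ there is $e\in\cC$, depending linearly on $(\phi^0,f)$, such that the solution $\phi=\cT(\phi^0,f)$ of
\[
\phi_t+H\phi=f,\qquad\phi|_{t=0}=\phi^0+e
\]
satisfies $\|\phi\|_\cX+\|e\|_\infty\le C(\|\phi^0\|_\beta+\|f\|_\cY)$. The constant does not depend on the tail.
\end{prop}

\begin{proof}
Assume $\|\phi^0\|_\beta+\|f\|_\cY\le1$, and consider first the solution with $e=0$,
\[
v(\tau)=S(1-\tau)\phi^0+\int_\tau^1S(\tau'-\tau)f(\tau')\,d\tau' .
\]
We claim that $v=\sum_{j\le k}\tau^jv_j+v_*$, where
\begin{equation}\label{claim}
\|v_j\|_{\gamma'}\le C,\qquad\|(v_0,\dots,v_k)\|_{\cJ_0}\le C,\qquad\|v_*(\tau)\|_\beta\le C\tau^\nu .
\end{equation}
Granting this, let $e$ be given by Proposition \ref{prop:jets}, and apply \eqref{claim} once more to the datum $e$. The coefficients of $\phi=v+S(1-\tau)e$ are then bounded in $X_{\gamma'}\cap X^\circ_{\beta_j}\subset X_{\beta_j}$, which proves the proposition. By linearity, the claim splits into two cases.

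\emph{Case 1: $f_*=0$.} Write the integral as $\int_0^{1-\tau}S(t)f(\tau+t)\,dt$. Each $f_j$ is bounded in $X_{\gamma+2s-2\epsilon}$, so by \eqref{S1} the function $\|S(t)f_j\|_{\gamma'}$ is integrable at $t=0$. Consequently $v$ is bounded in $X_\beta$ for $\tau\in[0,1]$, and it is smooth in $\tau\in[0,\frac12]$ with values in $X_{\gamma'}$, with bounds on all derivatives. Differentiating $Hv=\partial_\tau v+f$ at $\tau=0$ gives $Hv_j=(j+1)v_{j+1}+f_j$ for $j\le k$, where $v_{k+1}\in X_{\gamma'}$ is the next Taylor coefficient. Now \eqref{claim} follows from Taylor's formula.

\emph{Case 2: $\phi^0=0$ and $f=f_*$.} Define
\[
v_j=\frac1{j!}\int_0^1H^jS(\tau')f(\tau')\,d\tau',\qquad0\le j\le k+1 .
\]
By \eqref{S1}, the integrand has norm at most $C(\tau')^{\nu-j-(\beta+2s-\sigma)/2s}$ in $X_\sigma$. By \eqref{eps}, this is integrable for $j\le k$ and $\sigma=\gamma'$, and also for $j=k+1$ and $\sigma=\gamma+2s-2\epsilon$. Since $Hv_j=(j+1)v_{j+1}$, the first two bounds in \eqref{claim} hold.

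For the third, let $\tau_1=\min\{2\tau,1\}$ and write
\begin{align*}
v_*(\tau)={}&\int_\tau^{\tau_1}S(\tau'-\tau)f(\tau')\,d\tau'-\sum_{j\le k}\frac{\tau^j}{j!}\int_0^{\tau_1}H^jS(\tau')f(\tau')\,d\tau'\\
&+\int_{\tau_1}^1\Big(S(\tau'-\tau)-\sum_{j\le k}\frac{\tau^j}{j!}H^jS(\tau')\Big)f(\tau')\,d\tau' .
\end{align*}
By \eqref{S2}, \eqref{S1} and Taylor's formula, the norm of this expression in $X_\beta$ is at most
\[
C\tau^\nu+C\sum_{j\le k}\tau^j\int_0^{2\tau}(\tau')^{\nu-j-1}d\tau'+C\tau^{k+1}\int_{2\tau}^\infty(\tau')^{\nu-k-2}d\tau' .
\]
This is at most $C\tau^\nu$, because $k<\nu<k+1$.
\end{proof}

The next function replaces the mode $\psi_k$ of Section \ref{sec:mot}.

\begin{lemma}\label{lem:Psi}
There is a radial solution $\Psi$ of $\Psi_t+H\Psi=0$ on $[0,1]$, bounded in $\cX'$ uniformly in the tail, such that
\[
\Psi=\alpha(\tau)|x|^{-\gamma}+\tilde\Psi,\qquad|\tilde\Psi|\le C\sum_{j\le k}\tau^j|x|^{-\beta_j}\quad\text{for }|x|\le1 .
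\]
Here $\alpha(\tau)/\tau^k$ is smooth and positive on $[0,1]$, and equals $1$ at $\tau=0$. In particular, $|\tilde\Psi|\le C\tau^k|x|^{\epsilon-\gamma}$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{eps}, the tuple $(0,\dots,0,|x|^{-\gamma})$ lies in $\cJ_0$. By Proposition \ref{prop:jets}, there is a radial $e\in\cC$ such that $J_0e$ differs from it by a good tuple. Let $\Psi=S(1-\tau)e$ for $\tau\le\frac12$.

Both $\Psi$ and $H\Psi$ are smooth in $\tau$ with values in $X_{\gamma'}$, even for the tail $\omega^*$. By the last assertion of Lemma \ref{lem:exp} and the closed graph theorem, $\Psi=\alpha|x|^{-\gamma}+\tilde\Psi$, where $\alpha$ is smooth and $\tilde\Psi$ is smooth with values in $X^\circ_{\gamma-\epsilon}$. The choice of $e$ gives $\alpha=\tau^k+O(\tau^{k+1})$. It also shows that the $j$-th Taylor coefficient of $\tilde\Psi$ lies in $X^\circ_{\beta_j}$ for $j\le k$.

All assertions now follow from Taylor's formula, on a short interval $0\le\tau\le r^{2s}$. To finish, replace $\Psi$ by $r^{\gamma-2sk}\Psi(r^{2s}\tau,rx)$.
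\end{proof}

\subsection{The inner potential}
For small $b>0$ set
\[
\lambda=(b\alpha(\tau))^{1/d},\qquad b_*=b^{\nu/k},\qquad V=\one_\Omega\big(q-pQ_\lambda^{p-1}\big).
\]
Then $b^2\le b_*=o(b)$, and
\begin{equation}\label{lam}
\lambda\asymp b^{1/d}\rho,\qquad\lambda^{\beta-m}\asymp b_*\tau^\nu,\qquad\lambda^{2s}/\tau\le Cb^{2s/d}\tau^{2s/\theta-1}.
\end{equation}

Given $t_*\in[0,1)$ and $\ell\ge1$, let $\tau_*$ and $\lambda_*$ be the values of $\tau$ and $\lambda$ at time $t_*$. The \emph{window} of size $\ell$ at $t_*$ consists of the points
\[
(t_*+\lambda_*^{2s}t,\lambda_*x),\qquad-h\le t\le0,\qquad h=\min\{\ell^{2s},t_*/\lambda_*^{2s}\},
\]
and we use $(t,x)$ as coordinates on it. Fix $\ell$, and let either $b\to0$ (uniformly in $t_*$) or $t_*\to1$. By \eqref{lam}, on the window we have
\begin{equation}\label{window}
\tau/\tau_*\to1,\qquad\lambda/\lambda_*\to1,\qquad\|Q_{\lambda/\lambda_*}-Q\|_\infty\to0 .
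\end{equation}
When $b\to0$, we also have $\rho/\lambda_*\to\infty$.

\begin{prop}\label{prop:inner}
For all small $b$ there is a linear map $\mathcal S:X_\beta\times\cY\to\cX$ such that $\phi=\mathcal S(\phi^0,G)$ solves
\[
\phi_t+(H+V)\phi=G,\qquad\phi|_{t=0}=\phi^0+e,\qquad e\in\cC,
\]
and $\|\phi\|_\cX+\|e\|_\infty\le C(\|\phi^0\|_\beta+\|G\|_\cY)$. The constant is independent of $b$ and of the tail. Radial data give radial solutions.
\end{prop}

\begin{proof}
By \eqref{size}, multiplication by $V$ is bounded from $\cX$ to $\cY$, uniformly in $b$, and $V\phi$ has no polynomial part. We look for $\phi=\cT(\phi^0,f)$, where
\[
f+V\cT(0,f)=G-V\cT(\phi^0,0).
\]
By the method of continuity, which also applies within radial functions, it suffices to prove the following a priori estimate for $0\le\vartheta\le1$:
\begin{equation}\label{apriori}
f+\vartheta V\cT(0,f)=G\quad\Longrightarrow\quad\|f\|_\cY\le C\|G\|_\cY .
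\end{equation}

Let $\phi=\cT(0,f)$, so that $\phi_t+(H+\vartheta V)\phi=G$. On the window of size $\ell$ at $t_*$, put $z=\tau_*^{-\nu}\lambda_*^\beta\phi$. Below, $o(1)$ refers to $b\to0$ with $\ell$ fixed. By \eqref{size},
\[
|z|\le C\|f\|_\cY\big(|x|^{-\beta}+o(1)\big).
\]
By \eqref{window}, the rescaled potential $V$ differs from $q-pQ^{p-1}$ by $o(1)$ in $L^\infty$. Hence $z_t+L_az=g$, where $a=(1-\vartheta)q+\vartheta pQ^{p-1}$ is independent of time and
\[
|g|\le C\|G\|_\cY\big(|x|^{-\beta-2s}+o(1)\big)+o(1)\|f\|_\cY\big(|x|^{-\beta}+1\big).
\]
If $h<\ell^{2s}$, the window starts at the initial time. There $\phi\in\cC$, so $\|z(-h)\|_\infty=o(1)\|f\|_\cY$. In both cases Lemma \ref{lem:forget} gives
\[
|x|^\beta|z(0,x)|\le C\|G\|_\cY+\big(C(|x|/\ell)^{\delta/2}+o(1)\big)\|f\|_\cY\qquad(|x|\le\ell).
\]
On the rest of the inner region, $|x|^\beta|z(0,x)|\le C\|f\|_\cY$ by \eqref{size}. Now multiply by the factor $\min\{1,|x|^{-d}\}$ from \eqref{Vbound}, and take the supremum over $x$ and $t_*$. This yields
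\[
\|V\phi\|_\cY\le C\|G\|_\cY+\big(C\ell^{-\delta/2}+o(1)\big)\|f\|_\cY .
\]
Choosing $\ell$ large and then $b$ small, we obtain \eqref{apriori}.
\end{proof}

\section{The nonlinear problem}\label{sec:nl}

We first solve a problem in which the quadratic part of the nonlinearity is truncated, and then show that the truncation is inactive. There are two small parameters, $\eta$ and $b\le\eta$, chosen in this order. Constants $C$ depend on neither.

\subsection{A truncated problem}
To obtain finite energy we modify $U$ far from the origin. Let $\chi$ be smooth and radial, with $0<\chi\le1$, $\chi=1$ on $B_1$, and $\chi=|x|^{m-n-s}$ for $|x|\ge2$. Set
\[
R=b^{-1/s},\qquad\bar U=\chi(x/R)U,\qquad\omega=\min\{1,|x|^{-m},R^{n+s-m}|x|^{-n-s}\}.
\]
From now on we use this tail, for which $\bar U\asymp\omega_m$. By Appendix \ref{app:ker} and scaling,
\begin{equation}\label{E}
E:=\Ds\bar U-\bar U^p\quad\text{satisfies}\quad|E|\le CR^{-2s}\omega=Cb^2\omega .
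\end{equation}

Let $F(y)=(1+y)^p-1-py$. For $y\in\R$, let $[y]$ be the nearest point to $y$ in the interval
\[
|y|\le\eta\lambda^{-m}\jp{x/\lambda}^{\delta-\gamma}.
\]
For small $\eta$ we have $|[y]|\le C\eta Q_\lambda\le Q_\lambda/2$. The truncated problem is
\begin{equation}\label{trunc}
u_t+\Ds u=\begin{cases}
Q_\lambda^p+pQ_\lambda^{p-1}(u-Q_\lambda)+\cR&\text{in }\Omega,\\
|u|^{p-1}u&\text{outside }\Omega,
\end{cases}
\qquad\cR=Q_\lambda^pF\Big(\frac{[u-Q_\lambda]}{Q_\lambda}\Big).
\end{equation}
Since $3\delta\le d$,
\begin{equation}\label{Rbound}
|\cR|\le C\eta^2\lambda^{-m-2s}\jp{x/\lambda}^{-\beta-2s}.
\end{equation}
As a function of $u$, the term $\cR$ has Lipschitz constant at most $C\eta q$.

We look for a solution of the form
\[
u=\bar U-w,\qquad w=b\Psi+\phi,\qquad\|\phi\|_\cX\le b .
\]
Outside $\Omega$ we then have $|w|\le Cb\bar U$, so $u$ is positive there. Equation \eqref{trunc} becomes $\phi_t+(H+V)\phi=\mathcal N(\phi)$, where
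\begin{align*}
\mathcal N(\phi)={}&E-(q-p\bar U^{p-1})w-\one_{\Omega^c}\bar U^pF(-w/\bar U)\\
&-\one_\Omega\big(U^pF(-W_\lambda/U)+V(b\Psi-W_\lambda)+\cR\big).
\end{align*}

\begin{lemma}\label{lem:N}
We have $\|\mathcal N(0)\|_\cY\le Cb_*$. On the ball $\|\phi\|_\cX\le b$, the map $\mathcal N:\cX\to\cY$ has Lipschitz constant at most $C\eta$.
\end{lemma}

\begin{proof}
The first term is controlled by \eqref{E}. The factor $q-p\bar U^{p-1}$ is supported in $|x|\ge R$ and is $O(b^2)$. So multiplication by it maps $\cX'$ to $\cY$ with norm $O(b^2)$.

The terms supported in $\Omega$ have no polynomial part. In $\Omega$ we have $|b\Psi|+W_\lambda\le C\lambda^d|x|^{-\gamma}$, and also $W_\lambda\le U$. By \eqref{Vbound}, \eqref{Rbound} and \eqref{lam}, each of these three terms is at most
\[
C\lambda^{\beta-m}|x|^{-\beta-2s}\le Cb_*\tau^\nu|x|^{-\beta-2s}.
\]
Only $\cR$ depends on $\phi$, and by \eqref{size} it has Lipschitz constant at most $C\eta$ as a map from $\cX$ to $\cY$.

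For the remaining term, put $r=\min\{1,|x|\}$, so that $\tau\le r^\theta$ on $\Omega^c$. Let $\mathcal B$ be the Banach space of functions $y=\sum_{j\le k}\tau^jy_j(x)+y_*$ on $\Omega^c$, whose norm is the least $A$ with
\[
|y_j|\le Ar^{2\epsilon-j\theta}\quad(j<k),\qquad|y_k|\le Ar^{-k\theta},\qquad|y_*|\le A\tau^\nu r^{-\nu\theta}.
\]
Division by $\bar U$ is bounded from $\cX'$ to $\mathcal B$. In a product $yy'$, the terms of degree greater than $k$ can be put into the remainder, since $\tau r^{-\theta}\le1$ and $\nu<k+1$. So $\mathcal B$ is a Banach algebra, up to a constant in the norm. Moreover, the coefficients of a product satisfy the better bounds
\[
|(yy')_j|\le Cr^{4\epsilon-j\theta}\|y\|\|y'\|\quad(j<k),\qquad|(yy')_k|\le Cr^{2\epsilon-k\theta}\|y\|\|y'\| .
\]
As $\bar U^p\le C\omega_{m+2s}$, it follows that
\[
\|\one_{\Omega^c}\bar U^pyy'\|_\cY\le C\|y\|\|y'\|.
\]
Indeed, inside $\Omega$ the remainder is minus the Taylor polynomial, and there $\tau^jr^{-j\theta}\le\tau^\nu r^{-\nu\theta}$. Finally, $F$ is a convergent power series that starts with a quadratic term, and $\|w/\bar U\|_{\mathcal B}\le Cb$. Hence this term has norm $O(b^2)$ and Lipschitz constant $O(b)$.
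\end{proof}

We now choose the initial datum. With all functions evaluated at $t=0$, let
\[
\phi^0=\big(W_\lambda-\lambda^d|x|^{-\gamma}\big)\one_{B_1}-b\tilde\Psi\one_{B_\lambda}.
\]
By Proposition \ref{prop:Q} and Lemma \ref{lem:Psi}, $\|\phi^0\|_\beta\le Cb_*$. Let $g$ be any function with $|g|\le b_*\omega$.

By Proposition \ref{prop:inner} and Lemma \ref{lem:N}, for small $\eta$ and $b$ the map
\[
\phi\mapsto\mathcal S(\phi^0-g,\mathcal N(\phi))
\]
is a contraction on a ball of radius $Cb_*\le b$ in $\cX$. Its fixed point $\phi$ and the associated $e\in\cC$ are Lipschitz functions of $g$, and they are radial when $g=0$. This gives a solution $u$ of \eqref{trunc}. Its initial datum lies in $L^1\cap L^\infty$, and
\begin{equation}\label{data}
u|_{t=0}=Q_\lambda-b\tilde\Psi\one_{|x|\ge\lambda}+g-e\quad\text{in }B_1,\qquad\|e\|_\infty\le Cb_* .
\end{equation}

\subsection{Removing the truncation}
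Define
\[
z(t,x)=\lambda^mu(t,\lambda x)-Q(x).
\]

\begin{lemma}\label{lem:remove}
If $\eta$ and then $b$ are small enough, then $[u-Q_\lambda]=u-Q_\lambda$ in $\Omega$.
\end{lemma}

\begin{proof}
In $B_1$ we have
\begin{equation}\label{decomp}
u-Q_\lambda=\big(W_\lambda-\lambda^d|x|^{-\gamma}\big)-b\tilde\Psi-\phi .
\end{equation}
By Proposition \ref{prop:Q}, Lemma \ref{lem:Psi}, \eqref{size} and \eqref{lam}, this gives
\begin{equation}\label{z}
|z|\le C|x|^{-\beta}+C(\lambda|x|)^\epsilon|x|^{-\gamma}\quad(|x|<\rho/\lambda),\qquad|z|\le C|x|^{-m}\quad(|x|\ge\rho/\lambda).
\end{equation}
Thus $|z|\le C|x|^{-\beta}+o(1)$ as $b\to0$, uniformly in $t$ and $x$. By \eqref{data}, $\|z(0)\|_\infty=o(1)$.

On the window of size $\ell$ at $t_*$, put $z_*=\lambda_*^mu-Q$. By \eqref{window}, $z_*$ satisfies the same two bounds. It solves
\[
\partial_tz_*+L_az_*=g_*,\qquad a=pQ^{p-1},
\]
where \eqref{trunc}, \eqref{Rbound} and \eqref{window} give
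\begin{equation}\label{gstar}
|g_*|\le C\eta^2\jp x^{-\beta-2s}+o(1)(1+|z_*|).
\end{equation}
Here we also used that, outside the inner region, $\lambda_*^mu$ and $Q$ are $O(|x|^{-m})=o(1)$.

Let $\Lambda=\eta^{-2/\delta}$ and $\ell=\Lambda\eta^{-4/\delta}$. For small $b$, Lemma \ref{lem:forget} applies with $A=C\eta^2$ and $M\le C$. Since $z_*(0,\cdot)=z(t_*,\cdot)$, it shows that at all times
\[
|z|\le C\eta^2|x|^{-\beta}\qquad\text{for }|x|\le\Lambda .
\]
For $|x|\ge\Lambda$ we have $|z|\le C\Lambda^{-\beta}+o(1)\le C\eta^2$. Now apply Lemma \ref{lem:smooth} on the windows of size $1$, using \eqref{gstar} and the boundedness of $a$. It gives $\|z(t)\|_\infty\le C\eta^2$ for all $t$.

Altogether, $|z|\le C\eta^2\jp x^{-\beta}$ for $|x|\le\Lambda$. For $\Lambda\le|x|<\rho/\lambda$, \eqref{z} gives $|z|\le C|x|^{-\gamma}\le C\eta^2|x|^{\delta-\gamma}$. So $|z|\le\eta\jp x^{\delta-\gamma}$ for $|x|<\rho/\lambda$ if $\eta$ is small, which is the assertion.
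\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
Fix $\eta$ and $b$ as in Lemma \ref{lem:remove}, with $\eta$ small enough for the argument below. Then $u$ solves \eqref{eq} on $[0,1)$, and
\[
u=Q_\lambda(1+O(\eta))\quad\text{in }\Omega,\qquad u=\bar U(1+O(b))\quad\text{outside }\Omega .
\]
In particular, $u$ is bounded in $L^1\cap L^\infty$ on each $[0,t_1]$ with $t_1<1$. So it is the unique bounded solution with its initial datum, and $u(t)\in H^s$ for $t>0$ by the smoothing of $S_0$. This proves (ii).

For $x\ne0$, $u(t,x)$ converges as $t\to1$ to $\bar U-b\Psi_0-\phi_0$, where $\Psi_0$ and $\phi_0$ are the coefficients of $\tau^0$. Both are $O(|x|^{2\epsilon-m})$ at the origin. This proves (iii).

It remains to prove (i). From now on $o(1)$ means as $t\to1$, uniformly in $x$. For $|x|\le1$, the function $b\tilde\Psi$ and the polynomial part of $\phi$ are bounded by $C|x|^{\epsilon-m}(1+(\rho/|x|)^d)$. For $|x|\ge1$, both $u$ and $Q_\lambda$ are bounded. Since $b$ is now fixed, \eqref{decomp} gives
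\begin{equation}\label{M}
|z|\le M|x|^{-\beta}+o(1)
\end{equation}
for some finite $M$. Let $M_*$ be the infimum of all such $M$, and take any $M>M_*$.

We have $u=Q_\lambda(1+O(\eta))$ on all of $B_1$, because $W_\lambda\le CbU$ outside $\Omega$. Therefore, on windows of fixed size at $t_*\to1$,
\[
|g_*|\le C\eta Q^{p-1}|z_*|+o(1)\le C\eta M|x|^{-\beta-2s}+o(1).
\]
Given $\Lambda\ge1$, apply Lemma \ref{lem:forget} with $\ell=\Lambda\eta^{-2/\delta}$. For $t$ close to $1$, it gives $|z|\le C\eta M|x|^{-\beta}$ when $|x|\le\Lambda$. Elsewhere, $|z|\le M\Lambda^{-\beta}+o(1)$. Since $\Lambda$ is arbitrary, $M_*\le C\eta M$. Letting $M\downarrow M_*$, with $C\eta<1$, we find $M_*=0$.

So \eqref{M} holds for every $M>0$, and Lemma \ref{lem:smooth} gives $\|z(t)\|_\infty\to0$. Since $\alpha(\tau)\sim\tau^k$, we have $\lambda\sim\lambda_k$, and (i) follows.

Theorem \ref{thm1} is the case $g=0$. For Theorem \ref{thm2}, note that $\omega\ge\omega^*$, so every $g$ in a small ball of $Z$ is admissible. The corresponding initial datum differs from $u_0$ by $g$ plus an element of $\cC$. That element is a Lipschitz function of $g$ and vanishes at $g=0$. \qed

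\appendix

\section{The regular steady state}\label{app:Q}

We prove Proposition \ref{prop:Q}. Write $Q=U(1-y)$ with $y=y(r)\in[0,1]$. Since $U=I(U^p)$, the equation $Q=I(Q^p)$ becomes
\[
y=P\big(g(y)\big),\qquad Py=U^{-1}I(U^py),\qquad g(y)=1-(1-y)^p .
\]
The operator $P$ is a multiplicative convolution with a probability density, and $Pr^{-z}=\frac{\kappa(m)}{\kappa(m+z)}r^{-z}$. On $[0,1]$ the function $g$ is increasing, and $py-Cy^{1+\delta/d}\le g(y)\le py$.

Since $p\kappa(m)=\kappa(\gamma)$, the function $\bar y=\min\{1,r^{-d}\}$ satisfies $Pg(\bar y)\le\bar y$. For $M\ge1$, let $\underline y=(r^{-d}-Mr^{-d-\delta})_+$. Then $\underline y\le\bar y$, and
\[
Pg(\underline y)\ge r^{-d}-\Big(\frac{\kappa(\gamma)}{\kappa(\beta)}M+C\Big)r^{-d-\delta}.
\]
As $\kappa(\beta)>\kappa(\gamma)$, we get $Pg(\underline y)\ge\underline y$ for large $M$. Monotone iteration from $\bar y$ gives a non-increasing solution with $\underline y\le y\le\bar y$. Its limit at $r=0$ is a positive fixed point of $g$, so it equals $1$.

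Thus $0<Q\le U$, and $Q=o(U)$ at the origin. To see that $Q$ is bounded, fix $\sigma>0$ with $p\sigma<2s$, and $0<c_0<\min\{\kappa(\sigma),\kappa(m)\}$. For small $r$,
\[
Q\le h+c_0I(|x|^{-2s}Q),\qquad h=I(\one_{B_r^c}Q^p).
\]
The function $h$ is bounded and $h\le U$, so $h\le C|x|^{-\sigma}$. By \eqref{riesz}, the operator $c_0I(|x|^{-2s}\,\cdot\,)$ is a strict contraction for both weights $|x|^{-m}$ and $|x|^{-\sigma}$. Iterating gives $Q\le C|x|^{-\sigma}$. Then $Q=I(Q^p)$ is bounded and continuous, and hence $Q\asymp\jp x^{-m}$.

The bounds on $W$ follow from $\underline y\le y\le\bar y$, after a dilation that makes the coefficient of $|x|^{-\gamma}$ equal to $1$. \qed

\section{Bounds for the free kernels}\label{app:ker}

Let $|\mu|=1$ and $|\arg\mu|\le3\pi/4$. The symbols $e^{-|\xi|^{2s}}$ and $(|\xi|^{2s}+\mu)^{-1}$ differ from their values at $0$ by functions whose derivatives of order $j$ are $O(|\xi|^{2s-j})$ for $|\xi|\le1$. At infinity the first decays rapidly, and the second is a symbol of order $-2s$. A dyadic decomposition therefore shows that the kernel of $S_0(1)$ is $O(\jp x^{-n-2s})$, and that
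\[
|G_\mu(x)|\le C\min\{|x|^{2s-n},|x|^{-n-2s}\}.
\]
Since $G_\mu=I-\mu I*G_\mu$, it follows that $G_\mu(x)/I(x)\to1$ as $x\to0$, uniformly in $\mu$. This gives the bound used in Lemma \ref{lem:res}.

We finally check \eqref{E}. By scaling, it suffices to show that $|E|\le C\jp x^{-n-s}$ when $R=1$. In $B_1$ we have $E=\Ds(\bar U-U)$, which is bounded because $\bar U-U$ has bounded derivatives of all orders. For $|x|\ge1$, clearly $\bar U^p\le C|x|^{-n-s}$. Split $\bar U$ into an integrable function supported in $B_{1/2}$ and smooth dyadic pieces. The first part contributes $O(|x|^{-n-2s})$ to $\Ds\bar U$, and the piece at scale $2^i$ contributes at most $C2^{-i(n+3s)}\jp{2^{-i}x}^{-n-2s}$. The sum is $O(|x|^{-n-2s})$.

\end{document}
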